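\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\a{\alpha}
\def\e{\varepsilon}
\def\th{\theta}
\def\k{\kappa}
\def\Om{\Omega}
\def\D{\mathcal{D}}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Singularities of the $\k^\a$ flow in $\R^2$]{Singularities of the flow by small powers of the curvature in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the singularities of compact convex solutions of the $\k^\a$ flow in $\R^2$ in the remaining range $\a\in(0,\frac13)$. A solution that is not asymptotically homothetic shrinks along two fixed perpendicular axes at the rates $|t|^a$ and $|t|^b$, and converges to a limiting shape after the corresponding linear rescaling. The exponents $a<b$ and the shape depend only on $\a$. This behaviour is generic, the curvature blows up like $|t|^{-(1-a)/\a}$, and the singularity model is the translating solution. The main step is a uniqueness theorem for ancient solutions of a degenerate anisotropic flow. It also gives the sharp asymptotics of all compact convex ancient solutions of the $\k^\a$ flow for $\a\in(\frac13,\frac12)$.
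\end{abstract}

\maketitle

\section{Introduction}

Let $\a>0$. A family of convex curves $\Gamma_t=\partial\Om_t\subset\R^2$ is a solution of the \emph{$\k^\a$ flow} if it has parametrizations $X(\cdot,t)$ with
\begin{equation}\label{flow}
\langle\partial_tX,\nu\rangle=-\k^\a ,
\end{equation}
where $\nu$ is the outward unit normal and $\k$ is the curvature. By a \emph{compact convex solution} we mean a maximal solution consisting of smooth closed embedded curves of positive curvature. For $\a\le1$, the flow out of any closed convex curve is of this kind after the initial time \cite{BA98}. A compact convex solution shrinks to a point in finite time \cite{BA98}, and we always arrange that this happens at the origin at $t=0$. The solution is \emph{ancient} if it is defined for all $t<0$.

Ancient solutions are studied because they arise as blow-up limits at singularities, and much is known about the convex ones. They were classified for $\a=1$ by Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS} and Bourni, Langford and Tinaglia \cite{BLT}, and for $\a\in(\frac23,1)$ by Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCNSWW}. The compact ones were classified for $\a=\frac13$ by Chen \cite{Chen}, and for $\a<\frac13$ by K.~Choi and Sun \cite{CS}. The translating solutions were found by Urbas \cite{Urbas}.

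The singularities themselves are understood when $\a\ge\frac13$. A compact convex solution becomes round if $\a>\frac13$, by Gage and Hamilton \cite{GH} and Andrews \cite{BA98,BA03}, and elliptical if $\a=\frac13$ \cite{ST,BA96}. For $\a<\frac13$, solutions of bounded isoperimetric ratio approach one of the homothetic solutions listed in \cite{BA03}. However, Andrews \cite{BA02} discovered that in this range the isoperimetric ratio generically tends to infinity. As far as we know, neither the shape of these solutions, nor their rate of collapse, nor their blow-up limits have been determined. The possibility that translating solutions appear at such singularities is mentioned by B.~Choi, K.~Choi and Noh \cite{CCN}. In this paper we answer these questions. The answer is expressed through a nonlinear eigenvalue problem.

\begin{theorem}\label{thm:profile}
For each $\a\in(0,\frac12)$ there is exactly one pair $a,b>0$ with $2\a a+(1-\a)b=1$ for which the problem
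\begin{equation}\label{ode}
(-U'')^\a=bU-axU'\ \text{ in }(-1,1),\qquad U(\pm1)=0,\qquad U'(\pm1)=\mp\infty
\end{equation}
has an even concave solution. This solution is unique, and $b-a$ has the sign of $1-3\a$.
\end{theorem}

We write $P=\{(x,y):|x|\le1,\ |y|\le U(x)\}$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\a\in(0,\frac13)$. Every compact convex solution of the $\k^\a$ flow satisfies exactly one of the following as $t\to0$.
\begin{itemize}
\item[(I)] The curves $|t|^{-\frac1{1+\a}}\Gamma_t$ converge smoothly to a timeslice of a homothetically shrinking solution.
\item[(II)] After one rotation and one parabolic rescaling,
\begin{equation}\label{asymp}
d_{\mathcal H}\Big(\diag(|t|^{-a},|t|^{-b})\,\Om_t,\ P\Big)=O\big(e^{-\delta|\log|t||}\big),\qquad
|t|^{\frac{1-a}\a}\max_{\Gamma_t}\k\to a^{\frac1\a},
\end{equation}
where $d_{\mathcal H}$ is the Hausdorff distance and $\delta=\delta(\a)>0$. When the flow is rescaled by its maximal curvature about either of the points with normal $\pm e_1$, it converges locally smoothly to the translating solution of unit speed.
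\end{itemize}
Alternative {\rm(II)} holds for an open and dense set of smooth initial curves of positive curvature. This set contains all such curves with fewer than six vertices, and all those whose isoperimetric ratio exceeds a constant depending only on $\a$.
\end{theorem}

In particular, every ellipse other than a circle satisfies (II). Since $a<\frac1{1+\a}<b$, the curvature in (II) exceeds the scale invariant rate $|t|^{-1/(1+\a)}$ by a power of $|t|$. Together with the results quoted above, Theorem \ref{thm:main} identifies the singularity models for all powers.

\begin{corollary}\label{cor:models}
Let $\a>0$. Every limit, as $t\to0$, of rescalings of a compact convex solution by its maximal curvature, about points where the maximum is attained, is a compact homothetically shrinking solution or the translating solution. The translating solution occurs for some initial curve if and only if $\a<\frac13$.
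\end{corollary}

Above the affine power the same profile governs the other end of the time interval. The ancient solutions constructed in \cite{BCNSWW} for $\a\in(\frac12,1)$ lie in strips. For $\a\in(\frac13,\frac12]$, non-circular compact ancient solutions are expected to sweep out the plane instead \cite[Conjecture 1]{CS}. For $\a<\frac12$ we show that they do, and we find their exact size and shape.

\begin{theorem}\label{thm:ancient}
Let $\a\in(\frac13,\frac12)$. Every compact convex ancient solution other than the shrinking circle satisfies the conclusions of {\rm(II)} as $t\to-\infty$.
\end{theorem}

Scaling gives only one relation between $a$ and $b$, so the self-similarity in \eqref{asymp} is of the second kind in the sense of Barenblatt \cite{Bar}. We have no formula for the exponents, except that $a=b=\frac34$ when $\a=\frac13$. Exponents of this kind are known for radial solutions of the porous medium and fast diffusion equations \cite{AA,GP}, and counting intersections is a standard tool for such one-dimensional problems. Translating solutions are known to model the singularities formed by loops of immersed curves when $\a=1$ \cite{An91}.

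Our proof starts from the affine normalization familiar from the case $\a=\frac13$. A long thin solution, made round by a linear map, almost solves the anisotropic flow with speed $|\nu_2|^{1-3\a}\k^\a$. This limiting flow has a noncompact two-dimensional group $H$ of linear symmetries that do not change time. We use $H$ to show that it has essentially one ancient solution. The support functions of two bodies that are far apart in the direction of $H$ cross at most four times, so pairs of solutions with six or more crossings form a precompact set. By sliding along $H$ we show that this set is empty. On the other hand, $H$ is large enough to produce six crossings from any two solutions that are not related by it. The existence of $a$, $b$ and $P$ is a consequence of this uniqueness, and no shooting argument for \eqref{ode} is needed. Finally, an energy estimate of \L ojasiewicz type shows that a solution of \eqref{flow} cannot drift along $H$.

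Section \ref{sec:thin} contains the affine invariant estimates and the passage to the limiting flow. In Section \ref{sec:profile} we classify its ancient solutions and prove Theorem \ref{thm:profile}. The remaining results are proved in Section \ref{sec:class}.

\section{Thin solutions of the $\k^\a$ flow}\label{sec:thin}

From now on $\a\in(0,\frac12)$, and
\[
\beta=\tfrac1\a-3>-1,\qquad \gamma=\tfrac{2\a}{1-\a}>0 .
\]
We parametrize convex curves by the angle $\th$ of the normal $\nu=(\cos\th,\sin\th)$. Let $h(\th,t)$ be the support function of $\Om_t$, let $r=h_{\th\th}+h$ be the radius of curvature, and let $V=-h_t$ be the speed. Under \eqref{flow} we have $V=r^{-\a}$ and
\begin{equation}\label{Vt}
V_t=\a V^{1+\frac1\a}(V_{\th\th}+V).
\end{equation}
The Harnack inequality \cite{BA94,Chow} says that, for a compact convex solution on $[t_0,0)$,
\begin{equation}\label{harnack}
(t-t_0)^{\frac\a{1+\a}}\,V(\th,t)\ \text{ is nondecreasing in }t .
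\end{equation}
We will also use Angenent's form of Sturm's theorem.

\begin{theorem}[\cite{An88}]\label{sturm}
Let $Y$ be a smooth solution of $Y_t=c_2Y_{\th\th}+c_1Y_\th+c_0Y$, where the coefficients are smooth and $c_2>0$. Suppose that the domain is $S^1\times[t_1,t_2]$ and $Y(\cdot,t_1)\not\equiv0$, or that it is $[\th_1,\th_2]\times[t_1,t_2]$ and $Y$ has no zero with $\th\in\{\th_1,\th_2\}$. Then for $t>t_1$ the number of zeros of $Y(\cdot,t)$ is finite and nonincreasing, and it drops across every time at which there is a multiple zero.
\end{theorem}

\subsection*{The translating solution}
Let $G$ be the convex curve with $\k^\a=\cos\th$, $|\th|<\frac\pi2$, whose point with normal $e_1$ is the origin. Then $G-te_1$ is the translating solution of unit speed \cite{Urbas}. Since $\a<\frac12$, the integral $\int_0^{\pi/2}(\cos\th)^{1-1/\a}d\th$ diverges, so $G$ is a graph over the whole $y$-axis.

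\subsection*{Linear changes of variables}
For $\e\in[0,1]$ set $\mu_\e(\xi)=(\e^2\xi_1^2+\xi_2^2)^{\beta/2}$. Since $\beta>-1$, the map $\e\mapsto\mu_\e$ is continuous from $[0,1]$ to $L^1(S^1)$. Treating the sets $\{|\sin\th|\ge\sqrt\e\}$ and $\{|\sin\th|<\sqrt\e\}$ separately, we find
\begin{equation}\label{weights}
\|\mu_\e-\mu_0\|_{L^1(S^1)}\le C\big(\e+\e^{\frac{1+\beta}2}\big).
\end{equation}
We say that a family of convex bodies \emph{solves} $(F_\e)$ if $h$ is $C^1$ in $(\th,t)$, the speed $V=-h_t$ is positive, and for each $t$
\begin{equation}\tag{$F_\e$}
h_{\th\th}+h=\mu_\e V^{-\frac1\a}
\end{equation}
in the sense of distributions on $S^1$. Thus $(F_1)$ is the $\k^\a$ flow, and $(F_0)$ is the flow with speed $|\nu_2|^{1-3\a}\k^\a$. By interior parabolic regularity, solutions are smooth, except possibly when $\e=0$ and $\th$ is one of the two \emph{singular directions} $0$ and $\pi$.

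We extend $h$ and $V$ to $\R^2$ with homogeneity $1$, and $r$ with homogeneity $-3$. The weight $rV^{1/\a}$ then has homogeneity $\beta$. If $M$ is an invertible matrix and $\sigma>0$, the family $M^{-1}\Om_{\sigma t}$ has support function $h(M^{-T}\xi,\sigma t)$, speed $\sigma V(M^{-T}\xi,\sigma t)$ and radius of curvature $(\det M)^{-2}r(M^{-T}\xi,\sigma t)$. A weight $\mu$ is therefore replaced by $\sigma^{1/\a}(\det M)^{-2}\mu(M^{-T}\xi)$. For a lower triangular matrix $M$ with positive diagonal, put
\[
\chi(M)=M_{11}^{2\a}M_{22}^{1-\a}.
\]
We obtain the following two facts.
\begin{itemize}
\item If $\Om_t$ solves $(F_1)$ and $M$ is diagonal with $\e=M_{22}/M_{11}\le1$, then $M^{-1}\Om_{\chi(M)t}$ solves $(F_\e)$.
\item If $\Om_t$ solves $(F_0)$, then so does $M^{-1}\Om_{\chi(M)t}$.
\end{itemize}
In particular, $(F_0)$ is invariant, with no change of time, under the group
\[
H=\left\{\begin{pmatrix}\lambda&0\\ q&\lambda^{-\gamma}\end{pmatrix}:\lambda>0,\ q\in\R\right\}.
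\]
It is also invariant under translations in space and time, parabolic rescalings, and the reflections in the coordinate axes.

\subsection*{Affine invariant estimates}
We call a solution of $(F_\e)$ \emph{$\Lambda$-controlled} on an interval of negative times if, at each of these times, $h>0$ on $S^1$ and for all $\xi,\eta\in\R^2$
\begin{equation}\label{control}
\Lambda^{-1}h\le|t|V\le\Lambda h,\qquad h(-\xi)\le\Lambda h(\xi),\qquad |t|\,|V(\xi)-V(\eta)|\le\Lambda h(\xi-\eta).
\end{equation}
It is \emph{controlled} if this holds for some $\Lambda$. These conditions are unchanged when $\Om_t$ is replaced by $M^{-1}\Om_{\sigma t}$. By the first one, a controlled solution on $(-\infty,0)$ shrinks to the origin as $t\to0$.

\begin{proposition}\label{estimates}
There are constants $C$ and $\Lambda$, depending only on $\a$, such that the following holds for every compact convex solution of the $\k^\a$ flow on $[t_0,0)$.
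\begin{itemize}
\item[(i)] The diameter $d(t)$ and the least width $w(t)$ of $\Om_t$ satisfy
\[
C^{-1}|t|\le d(t)^{2\a}w(t)^{1-\a}\le C|t| .
\]
\item[(ii)] The solution is $\Lambda$-controlled on $[t_0/2,0)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $t_1\in[t_0,0)$. By John's lemma, after a rotation there is a diagonal matrix $M$ such that $M^{-1}\Om_{t_1}$ lies between two concentric discs of radii $1$ and $2$. Its entries $M_{11}\ge M_{22}$ are comparable to $d(t_1)$ and $w(t_1)$. The family $M^{-1}\Om_{\chi(M)t}$ solves $(F_\e)$ for some $\e\in(0,1]$.

Let $Q$ be the origin symmetric convex body with radius of curvature $\mu_\e$. Its support function $\frac14\int|\sin(\th-s)|\mu_\e(s)\,ds$ lies between positive constants $c_1$ and $c_2$ that do not depend on $\e$. The speed which $(F_\e)$ assigns to the dilate $RQ$ is $R^{-\a}$. Hence translates of $R(t)Q$ are inner barriers if $R'=-R^{-\a}/c_1$ and outer barriers if $R'=-R^{-\a}/c_2$. The remaining time of existence $|t_1|/\chi(M)$ is thus bounded above and below, which is (i).

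Now let $t_1\ge t_0/2$. Multiplying $M$ by a bounded factor, we may assume $\chi(M)=|t_1|$. The new family is then defined on $[-2,0)$. We denote its support function and speed by $h$ and $V$, and verify \eqref{control} at $t=-1$. There $0\le h\le C$ on $S^1$. Since \eqref{harnack} is preserved by the change of variables,
\[
h(\cdot,-1)=\int_{-1}^0V\,dt\ge\tfrac12V(\cdot,-1).
\]
It also follows from \eqref{harnack} that $(t+2)^{-1/(1+\a)}r$ is nonincreasing. As $r_t=-(V_{\th\th}+V)$, this gives $V_{\th\th}+V\ge-r/(1+\a)$ at $t=-1$. So $V+h/(1+\a)$ is the support function of a convex set of bounded size, and $V$ is Lipschitz with a constant depending only on $\a$.

It remains to bound $v=\min_{S^1}V(\cdot,-1)$ from below, and we may suppose $v\le1$. We have $V\le Cv$ on an arc of length $v$. If $\beta\ge0$ then $\mu_\e\ge|\sin\th|^\beta$, and if $\beta<0$ then $\mu_\e\ge1$. The perimeter is bounded, so
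\[
C\ge\int_{S^1}\mu_\e V^{-\frac1\a}d\th\ge c\,v^{1+\max\{\beta,0\}-\frac1\a}.
\]
The exponent is $-2$ or $1-\frac1\a$, and hence $v\ge c$. Thus $h$ and $V$ are bounded above and below on $S^1$, and \eqref{control} follows.
\end{proof}

We measure thinness by $\rho(t)=|\Om_t|/d(t)^2$, where $|\cdot|$ is the area. It is comparable to $w/d$ and to the reciprocal of the isoperimetric ratio. Since $w$ is nonincreasing, part (i) gives, for $N\ge1$,
\begin{equation}\label{slow}
d(t/N)\ge cN^{-\frac1{2\a}}d(t),\qquad \rho(t/N)\le CN^{\frac1{2\a}}\rho(t).
\end{equation}

\begin{lemma}\label{compact}
Let $\Om^j$ be $\Lambda$-controlled solutions of $(F_{\e_j})$ on $(T_j,0)$, where $T_j\to-\infty$ and $\e_j\to\e$. Suppose that $R^{-1}\le h_j(\cdot,-1)\le R$ on $S^1$ for some $R$. Then a subsequence converges to a $\Lambda$-controlled solution of $(F_\e)$ on $(-\infty,0)$, in the sense that $h_j$, $\partial_\th h_j$ and $V_j$ converge locally uniformly on $S^1\times(-\infty,0)$.
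\end{lemma}

\begin{proof}
By \eqref{control}, on compact time intervals $h_j$ and $V_j$ are bounded above and below and are uniformly Lipschitz in $\th$. By the equation, the functions $\partial_\th^2h_j(\cdot,t)$ are uniformly integrable. So $h_j\to h$ and $\partial_\th h_j\to h_\th$ locally uniformly along a subsequence. If $t_j\to t<0$, every uniform limit $V$ of a subsequence of $V_j(\cdot,t_j)$ satisfies $\mu_\e V^{-1/\a}=(h_{\th\th}+h)(\cdot,t)$, and this determines $V$. Hence $V_j$ converges locally uniformly as well, and the equation and \eqref{control} pass to the limit.
\end{proof}

\begin{corollary}\label{limit}
Let $\Om^j$ be compact convex solutions of the $\k^\a$ flow on $[N_jt_j,0)$, with $N_j\to\infty$ and $\rho_j(t_j)\to0$. After rotating them and passing to a subsequence, there are diagonal matrices $M_j$ with $(M_j)_{22}/(M_j)_{11}\to0$ such that $M_j^{-1}\Om^j_{|t_j|t}$ converges to a controlled ancient solution of $(F_0)$. In particular, such ancient solutions exist.
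\end{corollary}

\begin{proof}
Take the matrices with $\chi(M_j)=|t_j|$ from the proof of Proposition \ref{estimates} and apply Lemma \ref{compact}. For the last statement, start the flow from ellipses whose axis ratio tends to zero. By \eqref{slow}, the hypotheses hold if $N_j\to\infty$ slowly enough.
\end{proof}

\section{Constructing the limiting profile}\label{sec:profile}

In this section we show that $(F_0)$ has only one controlled ancient solution modulo $H$. We first need a version of Sturm's theorem that allows for the singular directions.

Let $\Om$ and $\Om'$ solve $(F_0)$, with support functions $h>0$ and $h'$ and speeds $V$ and $V'$. The difference $Y=h-h'$ satisfies
\begin{equation}\label{lin}
Y_{\th\th}+Y=\mu_0\big(V^{-\frac1\a}-(V')^{-\frac1\a}\big)=\mu_0\,m\,Y_t ,
\end{equation}
where $m$ is positive and continuous, and smooth away from the singular directions. Let $Z(\Om,\Om';t)$ be the number of sign changes of $Y(\cdot,t)$. This is the supremum of the even numbers $2k$ for which $Y(\cdot,t)$ takes strictly alternating signs at $2k$ cyclically ordered points. It is lower semicontinuous under uniform convergence, and it is unchanged if one invertible linear map is applied to both bodies. If all zeros of $Y(\cdot,t)$ are simple, it is unchanged by $C^1$-small perturbations.

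The second derivative test takes the following form. Let $u$ be $C^1$ and satisfy $u_{\th\th}+u=\mu_0F$ with $F$ continuous. Then
\begin{equation}\label{touch}
u(\th_0)=0\ \text{ and }\ u\le0\text{ near }\th_0\quad\Longrightarrow\quad F(\th_0)\le0 ,
\end{equation}
because $u(\th)=\int_{\th_0}^\th\sin(\th-s)\mu_0(s)F(s)\,ds$.

\begin{lemma}\label{zeros}
\begin{itemize}
\item[(i)] $Z(\Om,\Om';t)$ is nonincreasing in $t$. If $Y(\cdot,t_1)\equiv0$, then $Y\equiv0$ for $t\ge t_1$.
\item[(ii)] If $Z(\Om,\Om';t)$ is finite for $t\in(t_1,t_2)$ and $Y\not\equiv0$ on $S^1\times(t_1,t_2)$, then at some time in $(t_1,t_2)$ all zeros of $Y$ are simple.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We work on a compact time interval $[t_1,t_2]$. Suppose that $Y/h$ has a spatial local maximum with value $\eta>0$. Applying \eqref{touch} to $Y-\eta h$ gives $mY_t\le\eta V^{-1/\a}$ there. So for large $C$ the function $\zeta=e^{-Ct}Y/h$ has $\zeta_t<0$ at positive spatial local maxima, and likewise $\zeta_t>0$ at negative spatial local minima. It follows that each of the inequalities $Y\ge0$ and $Y\le0$ is preserved in time on $S^1$, and also on an arc as long as it holds at the endpoints.

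Suppose that $(-1)^i\zeta(\th_i,t_2)\ge\eta>0$ at $2k$ cyclically ordered points. The set of times in $[t_1,t_2]$ at which such points exist is closed. At its first time, move each $\th_i$ to a maximum point of $|\zeta|$ in its component of $\{\zeta\ne0\}$. If this time were larger than $t_1$, the inequalities would hold at these points slightly earlier. So it equals $t_1$, which proves the monotonicity.

(ii) Shrinking the interval, we may assume that $Y(\cdot,t)\not\equiv0$ for every $t$. We claim that $Y$ and $Y_\th$ cannot both vanish at a singular direction $\th_0$ throughout an open time interval.

Suppose that they do, and let $t'$ belong to that interval. As $Y(\cdot,t')$ has finitely many sign changes, there is a nonsingular $\th_1\in(\th_0,\th_0+2\pi)$ such that, up to a change of sign, $Y(\cdot,t')\ge0$ on $[\th_0,\th_1]$ and $Y(\th_1,t')>0$. Both properties persist on some interval $[t',t'']$. Let $\th_*\in[\th_0,\th_1)$ be the last singular direction before $\th_1$. By the strong maximum principle, $Y>0$ on $(\th_*,\th_1]\times(t',t'']$. Given $t'<s_1<s_2\le t''$, consider
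\[
\psi=c\big(\Phi(\th)-k(s_2-t)\cos(\th-\th_*)\big)\qquad\text{on }[\th_*,\th_*+l]\times[s_1,s_2],
\]
where $\Phi_{\th\th}+\Phi=\mu_0$, $\Phi(\th_*)=0$ and $\Phi_\th(\th_*)=1$. Choose first $k>0$ with $k\max m<1$, then $l\in(0,1)$ so small that $\th_*+l\le\th_1$ and $\psi(\cdot,s_1)\le0$, and then $c>0$ so small that $\psi\le Y$ at $\th=\th_*+l$. Thus $\psi\le Y$ on the parabolic boundary. At a positive maximum of $(\psi-Y)/\cos(\th-\th_*)$ we would have $\psi_t\ge Y_t$, whereas \eqref{touch} gives $Y_t\ge c/m>ck\ge\psi_t$. Hence $Y(\cdot,s_2)\ge c\Phi$ to the right of $\th_*$.

If $\th_*=\th_0$, this is a contradiction. Otherwise $Y$ is $C^1$ and nonnegative on both sides of $\th_*$, so $Y(\th_*,s_2)>0$ for all $s_2\in(t',t'']$. We then repeat the argument on $[\th_0,\th_*]$. This proves the claim.

By the claim, there is a smaller time interval on which $(Y,Y_\th)\ne0$ in fixed neighbourhoods of both singular directions. Shrinking it again, we find points of these neighbourhoods, on both sides of each singular direction, at which $Y$ never vanishes. Theorem \ref{sturm}, applied on the two nonsingular arcs between these points, finishes the proof.
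\end{proof}

Next we consider two bodies that are far apart in the direction of $H$.

\begin{lemma}\label{far}
For every $R\ge1$ there is a compact set $H_R\subset H$ with the following property. If $K$ and $K'$ are convex bodies whose support functions are $C^1$ and take values in $[R^{-1},R]$ on $S^1$, and if $g\in H\setminus H_R$, then $h_{gK'}-h_K$ has at most four zeros.
\end{lemma}

\begin{proof}
Since $\gamma>0$, a subset of $H$ on which $\|g\|$ is bounded is precompact in $H$, and the same is then true for $\|g^{-1}\|$. So the singular values of $g$ satisfy $\sigma_1\to\infty$ and $\sigma_2\to0$ as $g$ leaves compact sets. After rotating $K$ and $K'$ we may replace $g$ by $\diag(\sigma_1,\sigma_2)$. If $(x,y)$ is the point of $\partial K'$ with normal in the direction $g\nu$, then
\[
h_{gK'}=\sigma_1x\cos\th+\sigma_2y\sin\th,\qquad \partial_\th h_{gK'}=-\sigma_1x\sin\th+\sigma_2y\cos\th .
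\]
At a zero of $h_{gK'}-h_K$ we have $R^{-1}\le h_{gK'}\le R$. The upper bound gives $\sigma_1|\cos\th|\le R^2$, so $\cos\th$ is small. The lower bound gives $\sigma_1x\cos\th\ge\frac1{2R}$, so $\sigma_1x$ is large and has the sign of $\cos\th$. As $|\partial_\th h_K|\le R$, the derivative of $h_{gK'}-h_K$ at the zero has the sign of $-\cos\th\sin\th\ne0$. Hence the zeros lie in the open quadrants, and there is at most one in each.
\end{proof}

Fix $\Lambda$, and let $\mathcal A$ be the set of $\Lambda$-controlled solutions of $(F_0)$ on $(-\infty,0)$. It is invariant under $H$, parabolic rescalings and the reflections in the axes. By Lemma \ref{compact}, the set $\mathcal A_R$ of its elements with $R^{-1}\le h(\cdot,-1)\le R$ on $S^1$ is compact. Moreover,
\begin{equation}\label{cocompact}
\mathcal A=H\cdot\mathcal A_{R_0}\qquad\text{for some }R_0=R_0(\a,\Lambda).
\end{equation}
Indeed, by John's lemma and \eqref{control}, $\Om_{-1}$ is comparable to an ellipse centred at the origin. This ellipse is the image of the unit disc under a lower triangular matrix $M$ with positive diagonal. At time $-1/\chi(M)$ the solution $M^{-1}\Om_{\chi(M)t}$ has support function comparable to $1$, and therefore speed comparable to $\chi(M)$. Its perimeter $\int\mu_0V^{-1/\a}$ is comparable to $1$, and so $\chi(M)$ is too. Thus a bounded multiple of $M$ lies in $H$.

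The following proposition is the heart of the argument.

\begin{proposition}\label{atmost}
If $\Om,\Om'\in\mathcal A$, then $Z(\Om,\Om';t)\le4$ for all $t<0$.
\end{proposition}

\begin{proof}
Suppose not. Let $\lambda_*$ be the supremum of $g_{11}$ over all $g\in H$ for which there are $\Om,\Om'\in\mathcal A$ and $t<0$ with
\begin{equation}\label{bad}
Z(\Om,\Om';t)\ge6\qquad\text{and}\qquad Z(\Om,g\Om';t)\ge6 .
\end{equation}
By lower semicontinuity, $\lambda_*>1$. Take a maximizing sequence $(\Om^j,\Om'^j,g_j,t_j)$. After a parabolic rescaling, $t_j=-1$. Applying one element of $H$ to both solutions conjugates $g_j$, which does not change $(g_j)_{11}$. So we may assume $\Om^j\in\mathcal A_{R_0}$. By \eqref{cocompact} and Lemma \ref{far}, both $\Om'^j$ and $g_j\Om'^j$ then lie in a fixed $\mathcal A_R$. In particular $g_j$ is bounded. Along a subsequence,
\[
\Om^j\to\Om,\qquad \Om'^j\to\Om',\qquad g_j\to g\in H,\qquad g_{11}=\lambda_* .
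\]

Let $t<-1$. By Lemma \ref{zeros}(i), the triples $(\Om^j,\Om'^j,g_j)$ satisfy \eqref{bad} at time $t$. Suppose that $Z(\Om,g\Om';t)\ge6$. Then there is $k\in H$ near the identity, with $k_{11}>1$, such that $Z(\Om^j,kg_j\Om'^j;t)\ge6$ for large $j$. The triples $(\Om^j,\Om'^j,kg_j)$ contradict the definition of $\lambda_*$. If $Z(\Om,\Om';t)\ge6$, we get a contradiction in the same way from the triples $(\Om^j,k^{-1}\Om'^j,g_jk)$. Hence
\[
Z(\Om,\Om';t)\le4\quad\text{and}\quad Z(\Om,g\Om';t)\le4\qquad\text{for all }t<-1 .
\]

If $\Om$ and $\Om'$ did not agree on $(-\infty,-1)$, then by Lemma \ref{zeros}(ii) the difference of their support functions would have at most four zeros, all simple, at some time $t<-1$. By $C^1$ convergence we would have $Z(\Om^j,\Om'^j;t)\le4$ for large $j$, which is false. So $\Om_t=\Om'_t$ for $t<-1$, and in the same way $\Om_t=g\Om'_t$. This is impossible, because $g$ multiplies the width in the $x$-direction by $\lambda_*>1$.
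\end{proof}

\begin{proposition}\label{atleast}
If $\Om,\Om'\in\mathcal A$ and $\Om_{t_1}\ne\Om'_{t_1}$, then $Z(\Om,\Om';t_1)\ge4$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{zeros}, at some time $t_2>t_1$ the difference of the support functions has at most two zeros, all simple. If $g\in H$, $s\in\R$ and $e\in\R^2$ are close to the identity, to $0$ and to $0$, then the pair $\Om_t$, $g\Om'_{t+s}+e$ has at most two sign changes at $t=t_2$. This remains true as long as both solutions exist.

Let $\ell_1,\ell_2$ be the widths of $\Om_t$ in the two coordinate directions, and let $\ell_1',\ell_2'$ be those of $\Om'_{t+s}$. Both solutions shrink to the origin at time $0$. So for $t$ near $0$ we can choose $s$ near $0$ with
\[
\ell_1^{2\a}\ell_2^{1-\a}=(\ell_1')^{2\a}(\ell_2')^{1-\a}.
\]
This relation persists if we apply a diagonal $g\in H$ to $\Om'$, and by taking $g$ near the identity we can ensure $\ell_1\ne\ell_1'$. Then $\ell_1-\ell_1'$ and $\ell_2-\ell_2'$ have opposite signs. Finally choose the small vector $e$ so that the two circumscribed rectangles with sides parallel to the axes are concentric. The difference of the support functions now alternates in sign at $e_1,e_2,-e_1,-e_2$, a contradiction.
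\end{proof}

The next theorem contains Theorem \ref{thm:profile}.

\begin{theorem}\label{liouville}
There are $a,b>0$ with $2\a a+(1-\a)b=1$, and a convex body $P$, symmetric in both axes and with $(1,0)\in\partial P$, such that the controlled ancient solutions of $(F_0)$ are exactly the families $gP_t$, $g\in H$, where
\[
P_t=\diag(|t|^a,|t|^b)\,P .
\]
The number $b-a$ has the sign of $1-3\a$. If $U$ is the function whose graph is the upper half of $\partial P$, then $(a,b,U)$ is the only triple with the properties in Theorem \ref{thm:profile}.
\end{theorem}

\begin{proof}
\emph{Uniqueness.} Any two controlled ancient solutions $\Om,\Om'$ belong to $\mathcal A$ for some $\Lambda$. Call the point $(h(0),h_\th(0))$ with normal $e_1$ the \emph{tip} of a body. Elements of $H$ map tips to tips, and $H$ acts simply transitively on $\{x>0\}$. Given $t_1<0$, there is thus a unique $g\in H$ such that $\Om_{t_1}$ and $g\Om'_{t_1}$ have the same tip. The difference $Y$ of their support functions has $Y(0)=Y_\th(0)=0$.

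Suppose that $Y\not\equiv0$. By Proposition \ref{atleast}, $Y$ alternates in sign at four points, and $\th=0$ lies between two consecutive ones. Compose $g$ with a small shear $(x,y)\mapsto(x,y+qx)$. This keeps the four signs and the condition $Y(0)=0$, and it gives $Y_\th(0)$ whichever sign we wish. One of the two choices produces six sign changes, contradicting Proposition \ref{atmost}. Hence $\Om_{t_1}=g\Om'_{t_1}$, and $\Om_t=g\Om'_t$ for $t\ge t_1$ by Lemma \ref{zeros}(i). For $t_1\le-1$ the element $g$ is determined by the tips at time $-1$. So $\Om=g\Om'$.

\emph{Self-similarity.} By Corollary \ref{limit} and what we have just shown, there is exactly one controlled ancient solution $P_t$ such that $P=P_{-1}$ has tip $(1,0)$. It coincides with its reflection in the $x$-axis. Its reflection in the $y$-axis and its parabolic rescalings also have their tips on the $x$-axis, so they are of the form $gP_t$ with $g$ diagonal. For the reflection, $g$ is the identity because the widths are unchanged. For the rescalings we obtain $P_{\sigma t}=M(\sigma)P_t$, where $M(\sigma)$ is diagonal and $\chi(M(\sigma))=\sigma$. The map $M$ is a continuous homomorphism, so $M(\sigma)=\diag(\sigma^a,\sigma^b)$ with $2\a a+(1-\a)b=1$.

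Let $p$ be the support function of $P$ and $(x,y)$ the point of $\partial P$ with normal $\nu$. At $t=-1$ the equation reads
\begin{equation}\label{profile}
p_{\th\th}+p=\mu_0V_P^{-\frac1\a},\qquad V_P=a\,x\nu_1+b\,y\nu_2 .
\end{equation}
As $V_P>0$, we have $a,b>0$. Since $p\in C^1$ and $p_{\th\th}+p>0$ almost everywhere, $\partial P$ has neither segments nor corners. On its upper half $\k=-\nu_2^3U''$ and $V_P=\nu_2(bU-axU')$, so \eqref{profile} becomes \eqref{ode}.

Conversely, any triple as in Theorem \ref{thm:profile} gives a solution $p\in C^1$ of \eqref{profile} with $V_P$ positive and continuous. We have
\[
V_P=(a\cos^2\th+b\sin^2\th)\,p+(b-a)\sin\th\cos\th\;p_\th ,
\]
and $\mu_0\sin\th$ is continuous, so $V_P\in C^1(S^1)$. Hence \eqref{control} holds at $t=-1$ for the corresponding self-similar family, and by invariance at all times. This family is therefore $P_t$.

\emph{The sign of $b-a$.} For $\a=\frac13$, \eqref{ode} is solved by $a=b=\frac34$ and $U=(\frac43)^{3/2}\sqrt{1-x^2}$. Let $\a\ne\frac13$, and let $m_1$ and $m_2$ be the probability measures on $S^1$ proportional to $p\,(p_{\th\th}+p)\,d\th$ and $p^{1-1/\a}\mu_0\,d\th$. The density $p^{1-1/\a}\mu_0$ is homogeneous of degree $-2$. So replacing $P$ by $\diag(\lambda,1)P$ multiplies its integral by $\lambda^{-1}$. The divergence theorem, and differentiation at $\lambda=1$, give respectively
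\begin{equation}\label{moments}
\int\frac{x\nu_1}p\,dm_1=\frac12,\qquad\int\frac{x\nu_1}p\,dm_2=\frac\a{1-\a}.
\end{equation}
Put $f=V_P/p=b-(b-a)x\nu_1/p$. By \eqref{profile}, $m_2$ is proportional to $f^{1/\a}m_1$. If $a=b$, then $m_1=m_2$, which contradicts \eqref{moments}. So $a\ne b$ and $f$ is not constant. Chebyshev's inequality for the increasing functions $f$ and $f^{1/\a}$ of $f$ now gives
\[
0<\int f\,dm_2-\int f\,dm_1=\frac{(b-a)(1-3\a)}{2(1-\a)} .\qedhere
\]
\end{proof}

\section{Classification of singularities}\label{sec:class}

We now return to the $\k^\a$ flow and assume $\a\ne\frac13$. To treat Theorems \ref{thm:main} and \ref{thm:ancient} together, set $t_*=0$ if $\a<\frac13$ and $t_*=-\infty$ if $\a>\frac13$. In both cases $|t|^{b-a}\to0$ as $t\to t_*$. We call a compact convex solution \emph{collapsing} if it is defined for $t$ near $t_*$ and $\liminf_{t\to t_*}\rho(t)=0$. We write $\tau=-\log|t|$. The letter $\delta$ denotes positive constants that depend only on $\a$ and may decrease from line to line.

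\begin{lemma}\label{thinner}
There are $\rho_0>0$, $N_0>2$ and $\vartheta<1$, depending only on $\a$, with the following property. If a compact convex solution is defined on $[N_0t,0)$ and $\rho(t)\le\rho_0$, then
\[
\rho(t/2)\le\vartheta\rho(t)\ \text{ if }\a<\tfrac13,\qquad \rho(2t)\le\vartheta\rho(t)\ \text{ if }\a>\tfrac13 .
\]
\end{lemma}

\begin{proof}
Consider any sequence as in Corollary \ref{limit}. By Theorem \ref{liouville}, the limit is $gP_t$ for some $g\in H$. Fix $\sigma>0$. The diameter of $\Om^j_{\sigma t_j}$, divided by $(M_j)_{11}$, tends to the width $2g_{11}\sigma^a$ of $gP_{-\sigma}$ in the $x$-direction. Its area, divided by $\det M_j$, tends to $\sigma^{a+b}|gP|$. Hence $\rho_j(\sigma t_j)/\rho_j(t_j)\to\sigma^{b-a}$. The lemma follows by contradiction, for any $\vartheta\in(2^{-|b-a|},1)$.
\end{proof}

Let $A=\diag(a,b)$ and $B=\diag(1,-\gamma)$. For a given solution, define $\phi(\tau)$ and $D(\tau)$ by
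\[
h(e_1,t)=e^{\phi}|t|^a,\qquad D=e^{-\tau A+\phi B},
\]
so that $\chi(D)=|t|$. Let
\[
u(\xi,\tau)=h(D^{-1}\xi,t),\qquad v(\xi,\tau)=|t|\,V(D^{-1}\xi,t),\qquad \e(\tau)=D_{22}/D_{11}.
\]
Thus $u$ is the support function of $D^{-1}\Om_t$, and $u(e_1,\tau)=1$.

\begin{proposition}\label{shape}
After a rotation, every collapsing solution satisfies, as $t\to t_*$,
\[
\e=O(e^{-\delta|\tau|}),\qquad u\to p\ \text{ in }C^1(S^1),\qquad v\to V_P\ \text{ in }C^0(S^1).
\]
\end{proposition}

\begin{proof}
Lemma \ref{thinner} can be iterated, and with \eqref{slow} it gives $\rho=O(e^{-\delta|\tau|})$. The body $\Om_t$ lies within distance $2\rho(t)d(t)$ of the line through any of its diameters. For $t\le t'\le t/2$, a diameter of $\Om_{t'}$ lies in $\Om_t$ and has length at least $c\,d(t)$, by \eqref{slow}. So the two diameters make an angle of at most $C\rho(t)$. We sum these angles over dyadic times using Lemma \ref{thinner}. The directions of the diameters converge as $t\to t_*$, and at time $t$ they are within $C\rho(t)$ of the limit. We rotate the limiting direction to the $x$-axis.

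For $t$ near $t_*$ we now have
\begin{equation}\label{box}
\Om_t\subset[-d,d]\times[-C\rho d,C\rho d],\qquad|\Om_t|=\rho d^2 .
\end{equation}
By Proposition \ref{estimates}, $D_{11}$ is comparable to $d$ and $D_{22}$ to $\rho d$. So $\e$ is comparable to $\rho$. By \eqref{box} and \eqref{control}, $u$ is bounded above and below on $S^1$.

Let $t_j\to t_*$. By Lemma \ref{compact} and Theorem \ref{liouville}, a subsequence of the flows $D(\tau_j)^{-1}\Om_{|t_j|t}$ converges to some $gP_t$, and $g_{11}=1$ because $u(e_1,\cdot)=1$. By \eqref{box}, for every $t<0$ the body $gP_t$ fills a fixed fraction of its circumscribed rectangle with sides parallel to the axes. This rectangle has area at least $4|g_{21}||t|^{2a}$, while $|gP_t|=|P||t|^{a+b}$. Since $a\ne b$, we must have $g_{21}=0$. So $g$ is the identity, and evaluating at $t=-1$ gives the claim.
\end{proof}

It remains to show that $\phi$ converges. For a matrix $M$ and a function $f$ of homogeneity $1$, write $\D_Mf(\xi)=\langle\nabla f(\xi),M\xi\rangle$. Then $V_P=\D_Ap$, and on $S^1$
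\[
\D_Af=(a\cos^2\th+b\sin^2\th)f+(b-a)\sin\th\cos\th\,f_\th .
\]
The linearization of \eqref{profile} is
\[
\LL f=f_{\th\th}+f+m\,\D_Af,\qquad\text{where now }\ m=\tfrac1\a\mu_0V_P^{-1-\frac1\a}\in L^1(S^1).
\]
Since $m$ is even, $\omega(\th)=\exp\int_0^\th(b-a)m(s)\sin s\cos s\,ds$ is periodic, and
\[
\omega\LL f=(\omega f_\th)_\th+qf\qquad\text{with }q\in L^1(S^1).
\]

\begin{lemma}\label{kernel}
The function $J=\D_Bp=x\nu_1-\gamma y\nu_2$ is $C^1$ and satisfies $\LL J=0$ and $J(0)=1$. Every $f\in W^{2,1}(S^1)$ with $f(0)=0$ satisfies
\[
\|f\|_{C^1}\le C\|\LL f\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $S=\xi_2\partial_1p=x\nu_2$. Like $V_P$, the functions $J$ and $S$ are $C^1$ because $\mu_0\sin\th$ is continuous. For $g\in H$, the solution $gP_t$ has support function $p(g^T\xi)$ and speed $V_P(g^T\xi)$ at $t=-1$. We differentiate $(F_0)$ at the identity along the diagonal subgroup and along the shears, and get
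\[
J_{\th\th}+J=-m\,\D_BV_P,\qquad S_{\th\th}+S=-m\,\xi_2\partial_1V_P .
\]
Now $\D_B$ commutes with $\D_A$, and $[\xi_2\partial_1,\D_A]=(a-b)\xi_2\partial_1$. Hence
\[
\LL J=0,\qquad\LL S=(b-a)mS .
\]
The zeros of $S$ are the multiples of $\frac\pi2$. On $[0,\frac\pi2]$ the function $x\nu_1$ decreases strictly to $0$ and $y\nu_2$ increases from $0$. By symmetry, $J$ has exactly one zero in each quadrant.

Let $f_0$ be the solution of $\LL f_0=0$ on $\R$ with $f_0(0)=0$ and $f_0'(0)=1$. Suppose that $f_0$ is $2\pi$-periodic. Its zeros interlace with those of $J$, so it has four in each period. Then $f_0$ and $S$ both vanish at $0$ and have their fourth positive zero at $2\pi$. This contradicts Sturm's comparison theorem, because $(b-a)m$ has a strict sign almost everywhere. So $f_0$ is not periodic.

On $[0,2\pi]$ write $f=f_1+f'(0)f_0$, where $f_1$ has zero Cauchy data at $0$. Gronwall's inequality gives $\|f_1\|_{C^1}\le C\|\LL f\|_{L^1}$. The Cauchy data of $f$ at $0$ and $2\pi$ agree and those of $f_0$ do not, so $|f'(0)|\le C\|f_1\|_{C^1}$.
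\end{proof}

\begin{proposition}\label{rate}
In the situation of Proposition \ref{shape} there is $\phi_*\in\R$ such that
\[
|\phi-\phi_*|+\|u-p\|_{C^0(S^1)}=O(e^{-\delta|\tau|}).
\]
\end{proposition}

\begin{proof}
The functions $u$ and $v$ satisfy
\[
u_\tau=-v+\D_Au-\phi'\D_Bu,\qquad u_{\th\th}+u=\mu_\e v^{-\frac1\a}.
\]
At $\xi=e_1$ the first equation reads $\phi'=a-v(e_1,\tau)$, so $\phi'\to0$. Put
\[
z=u-p,\qquad\zeta=z_\tau+\phi'J .
\]
Then $z$ vanishes at $\th=0$, $z\to0$ in $C^1$, and the first equation becomes
\[
V_P-v=\zeta-\D_Az+\phi'\D_Bz .
\]
In particular $\zeta\to0$ uniformly. Subtracting \eqref{profile} from the second equation, and using that $v\to V_P$ uniformly, we get
\[
z_{\th\th}+z=(1+o(1))\,m\,(V_P-v)+(\mu_\e-\mu_0)v^{-\frac1\a}.
\]
By \eqref{weights}, it follows that
\begin{equation}\label{zeq}
\LL z=m\zeta+mE+F,\qquad|E|\le o(1)\big(|\zeta|+|z|+|z_\th|\big),\qquad\|F\|_{L^1}=O(e^{-\delta|\tau|}).
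\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(\omega m\,d\th)$. Lemma \ref{kernel} and \eqref{zeq} give, for $t$ near $t_*$,
\begin{equation}\label{ell}
\|z\|_{C^1}\le C\|\zeta\|+O(e^{-\delta|\tau|}).
\end{equation}

Consider $Q(\tau)=\int(\omega z_\th^2-qz^2)\,d\th$, which tends to $0$ as $t\to t_*$. Since $\int\omega J\LL z=\int\omega z\LL J=0$, we obtain from \eqref{zeq} and \eqref{ell}
\[
-\tfrac12Q'=\int\omega z_\tau\LL z\,d\th=\int\omega\zeta\LL z\,d\th=(1+o(1))\|\zeta\|^2+O(e^{-\delta|\tau|}).
\]
Let $I(\tau)$ be the integral of $\|\zeta\|^2$ over $[\tau,\infty)$ if $t_*=0$, and over $(-\infty,\tau]$ if $t_*=-\infty$. Integrating the last identity and using \eqref{ell} again, we see that $I$ is finite and
\[
I\le|Q|+O(e^{-\delta|\tau|})\le C\|\zeta\|^2+O(e^{-\delta|\tau|})=-C\frac{dI}{d|\tau|}+O(e^{-\delta|\tau|}),
\]
where $C$ depends only on $\a$. Hence $I=O(e^{-\delta|\tau|})$. By the Cauchy--Schwarz inequality on unit intervals, the corresponding integral of $\|\zeta\|$ is also $O(e^{-\delta|\tau|})$.

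As $\zeta=\partial_\tau(z+\phi J)$, the function $z+\phi J$ converges exponentially fast in the norm $\|\cdot\|$. Since $z\to0$, the function $\phi$ has a finite limit $\phi_*$, and $\|z+(\phi-\phi_*)J\|=O(e^{-\delta|\tau|})$. The functions $z+(\phi-\phi_*)J$ are uniformly Lipschitz, and an arc of length $l\le1$ has $\omega m\,d\th$-measure at least $c\,l^{1+|\beta|}$. So they are $O(e^{-\delta|\tau|})$ uniformly. Their value at $\th=0$ is $\phi-\phi_*$, and the proposition follows.
\end{proof}

\begin{theorem}\label{collapsing}
Every collapsing solution satisfies the conclusions of {\rm(II)} as $t\to t_*$.
\end{theorem}

\begin{proof}
By Proposition \ref{rate}, $\diag(|t|^{-a},|t|^{-b})\Om_t$ converges to $e^{\phi_*B}P$ at the rate $e^{-\delta|\tau|}$. The parabolic rescaling $\sigma\Om_{t/\sigma^{1+\a}}$ adds $(1-(1+\a)a)\log\sigma$ to $\phi_*$, and
\[
1-(1+\a)a=(1-\a)(b-a)\ne0 .
\]
So we may arrange that $\phi_*=0$, which gives the first part of \eqref{asymp}. By homogeneity,
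\begin{equation}\label{speed}
|t|^{1-a}\k^\a(\nu,t)=e^{\phi}\,v\big((\nu_1,\e\nu_2),\tau\big)\longrightarrow V_P(\nu_1,0)=a|\nu_1|
\end{equation}
uniformly in $\nu\in S^1$. This gives the second part.

Let $t_j\to t_*$ and $k_j=\max_{\Gamma_{t_j}}\k$, and let $X_j\in\Gamma_{t_j}$ be the point with normal $e_1$. The quotient $k_j^{-1-\a}/|t_j|$ is comparable to $|t_j|^{(1-\a)(b-a)/\a}$, so it tends to zero. By \eqref{speed}, the speeds of the flows
\[
k_j\big(\Gamma_{t_j+sk_j^{-1-\a}}-X_j\big)
\]
converge to $|\cos\th|$, uniformly in $\th$ and locally uniformly in $s\in\R$. By interior estimates for \eqref{Vt}, the convergence is smooth on compact subsets of $\{|\th|<\frac\pi2\}$. So the corresponding arcs converge smoothly to $G-se_1$. Since $G$ is a graph over the whole $y$-axis and the curves are convex, their remaining parts leave every compact set. The normal $-e_1$ is treated in the same way.
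\end{proof}

\subsection*{Solutions that do not collapse}
Let $\a<\frac13$. The remaining solutions are described by the following results of Andrews.

\begin{theorem}[\cite{BA97,BA98,BA03}]\label{andrews}
Let $\a\in(0,\frac13)$. If the isoperimetric ratio of a compact convex solution stays bounded as $t\to0$, then $((1+\a)|t|)^{-1/(1+\a)}\Gamma_t$ converges smoothly to a curve whose support function is a positive solution of
\begin{equation}\label{shrinker}
f_{\th\th}+f=f^{-\frac1\a}\qquad\text{on }S^1 .
\end{equation}
Each such solution is either identically $1$ or has least period $2\pi/k$ for an integer $k\ge3$.
\end{theorem}

The next proposition shows that these solutions are exceptional. It gives a short proof of the genericity of collapse, which was first established in \cite{BA02}, as well as the criterion on vertices.

\begin{proposition}\label{six}
Let $\a\in(0,\frac13)$, and let two compact convex solutions on $[t_0,0)$ satisfy {\rm(I)}. Then the difference $\k_1(\cdot,t_0)-\k_2(\cdot,t_0)$ of their curvatures vanishes identically or changes sign at least six times.
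\end{proposition}

\begin{proof}
In the time $s=\tau/(1+\a)$, the rescaled speeds $f_i=((1+\a)|t|)^{\a/(1+\a)}\k_i^\a$ solve
\[
f_s=\a f^{1+\frac1\a}(f_{\th\th}+f)-\a f ,
\]
and they converge smoothly to solutions $f_i^\infty$ of \eqref{shrinker}. Suppose that the conclusion fails. The difference $Y=f_1-f_2$ solves a linear parabolic equation. By the maximum principle and Theorem \ref{sturm}, for all large $s$ it has at most four zeros, and they are simple.

Suppose first that $f_1^\infty\ne f_2^\infty$. The orbits of \eqref{shrinker} in the $(f,f_\th)$-plane are the point $(1,0)$ and nested closed convex curves around it. Our two orbits are nested or equal, and the outer one is traversed $k\ge3$ times. The difference of the two moving points never vanishes, and it winds $k$ times around the origin. So $f_1^\infty-f_2^\infty$ changes sign at least six times, a contradiction.

If $f_1^\infty=f_2^\infty$ is not constant, rotate the second solution by a small angle. This keeps the number of zeros of $Y$ at one large time, and we are in the previous case.

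Finally let $f_1^\infty=f_2^\infty=1$. The equation for $Y$ is then $Y_s=\a(Y_{\th\th}+Y)+Y$, up to coefficients that tend to zero smoothly. Let $\Pi$ be the $L^2$ projection onto trigonometric polynomials of degree at most two. For any solution $T$ of the equation for $Y$, the quantities $E_1=\|\Pi T\|_{L^2}^2$ and $E_2=\|T-\Pi T\|_{L^2}^2$ satisfy
\[
\tfrac12E_1'\ge(1-3\a)E_1-o(1)(E_1+E_2),\qquad\tfrac12E_2'\le(1-8\a)E_2+o(1)(E_1+E_2).
\]
Fix a large $s_0$. If $E_2(s_0)=0$, it follows that $E_2\le E_1$ and that $E_1$ is nondecreasing for $s\ge s_0$. So for each $s_1>s_0$ the map $T(s_0)\mapsto\Pi T(s_1)$ is an automorphism of the range of $\Pi$ whose inverse has norm at most one. Choose such a $T$ with $\Pi T(s_1)=\Pi Y(s_1)$. As $s_1\to\infty$ we have $Y(s_1)\to0$, and hence $T(s_0)\to0$. For large $s_1$, the solution $Y-T$ therefore has at most four zeros at $s_0$, and so at $s_1$. But then $(Y-T)(s_1)$ has the same sign as some nonzero trigonometric polynomial of degree at most two, which contradicts $\Pi(Y-T)(s_1)=0$.
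\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A collapsing solution satisfies (II) by Theorem \ref{collapsing}. Any other solution has bounded isoperimetric ratio and satisfies (I) by Theorem \ref{andrews}. The alternatives exclude each other because $a\ne b$.

By \eqref{slow} there is $\rho_1=\rho_1(\a)>0$ such that $\rho(t)<\rho_1$ implies $\rho(t/N_0)\le\rho_0$. By Lemma \ref{thinner}, a solution is thus collapsing if and only if $\rho<\rho_1$ at some time. This proves the statement on the isoperimetric ratio. Comparison with dilated copies shows that a solution and its lifespan depend continuously on the initial curve in the Hausdorff distance. So (II) is an open condition.

Suppose that a solution other than the circle satisfies (I). Applying Proposition \ref{six} to it and to the shrinking circle, we see that its initial curvature crosses a constant value at least six times. So the initial curve has at least six vertices.

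For density, let $h_0$ be the support function of a smooth curve of positive curvature. For small $c$, comparison and continuity provide $c'\in[-|c|,|c|]$ such that the curve with support function $h_0+c\cos2\th+c'$ has the same lifespan as the given curve. For two different values of $c$, the radii of curvature differ by a nonzero trigonometric polynomial of degree two, which changes sign at most four times. By Proposition \ref{six}, at most one value of $c$ leads to (I).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:models}]
For $\a\ge\frac13$ the rescaled curves converge smoothly to a circle or an ellipse \cite{GH,BA96,BA98,BA03}. For $\a<\frac13$ we apply Theorem \ref{thm:main}. In case (II), the normals at the points of maximal curvature approach $\pm e_1$ by \eqref{speed}. So rescaling about these points gives the same limits as rescaling about the points with normal $\pm e_1$.
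\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ancient}]
By \cite[Corollary 1.5]{CS}, for $\a>\frac13$ a compact convex ancient solution whose isoperimetric ratio stays bounded as $t\to-\infty$ is a shrinking circle. Every other one is collapsing, and Theorem \ref{collapsing} applies.
\end{proof}

\begin{remark}
The usual limiting construction shows that Theorem \ref{thm:ancient} is not vacuous. For $\a\in(\frac13,\frac12)$, the flow out of a thin ellipse becomes round, so after a parabolic rescaling it has $\rho(-1)=\frac1{10}$. By \eqref{slow}, its initial time tends to $-\infty$ as the ellipse degenerates. Proposition \ref{estimates} and Lemma \ref{compact}, with $\e_j=1$, then give an ancient limit that is not a circle.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BA94} B. Andrews, \emph{Harnack inequalities for evolving hypersurfaces}, Math. Z. 217 (1994), 179--197.

\bibitem{BA96} B. Andrews, \emph{Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. 43 (1996), 207--230.

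\bibitem{BA97} B. Andrews, \emph{Monotone quantities and unique limits for evolving convex hypersurfaces}, Internat. Math. Res. Notices (1997), no. 20, 1001--1031.

\bibitem{BA98} B. Andrews, \emph{Evolving convex curves}, Calc. Var. Partial Differential Equations 7 (1998), 315--371.

\bibitem{BA02} B. Andrews, \emph{Non-convergence and instability in the asymptotic behaviour of curves evolving by curvature}, Comm. Anal. Geom. 10 (2002), 409--449.

\bibitem{BA03} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003), 443--459.

\bibitem{An88} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{An91} S. Angenent, \emph{On the formation of singularities in the curve shortening flow}, J. Differential Geom. 33 (1991), 601--633.

\bibitem{AA} S. Angenent and D. G. Aronson, \emph{The focusing problem for the radially symmetric porous medium equation}, Comm. Partial Differential Equations 20 (1995), 1217--1240.

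\bibitem{Bar} G. I. Barenblatt, \emph{Scaling, self-similarity, and intermediate asymptotics}, Cambridge University Press, 1996.

\bibitem{BCNSWW} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler, \emph{Ancient solutions for flow by powers of the curvature in $\R^2$}, arXiv:2005.07642.

\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, arXiv:1903.02022.

\bibitem{Chen} S. Chen, \emph{Classifying convex compact ancient solutions to the affine curve shortening flow}, J. Geom. Anal. 25 (2015), 1075--1079.

\bibitem{CCN} B. Choi, K. Choi and D. Noh, \emph{Ancient Gauss curvature flows of bounded width}, arXiv:2510.05614.

\bibitem{CS} K. Choi and L. Sun, \emph{Classification of ancient flows by sub-affine-critical powers of curvature in $\R^2$}, arXiv:2012.01727.

\bibitem{Chow} B. Chow, \emph{On Harnack's inequality and entropy for the Gaussian curvature flow}, Comm. Pure Appl. Math. 44 (1991), 469--483.

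\bibitem{DHS} P. Daskalopoulos, R. Hamilton and N. \v Se\v sum, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. 84 (2010), 455--464.

\bibitem{GH} M. Gage and R. S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986), 69--96.

\bibitem{GP} V. A. Galaktionov and L. A. Peletier, \emph{Asymptotic behaviour near finite-time extinction for the fast diffusion equation}, Arch. Rational Mech. Anal. 139 (1997), 83--98.

\bibitem{ST} G. Sapiro and A. Tannenbaum, \emph{On affine plane curve evolution}, J. Funct. Anal. 119 (1994), 79--120.

\bibitem{Urbas} J. Urbas, \emph{Complete noncompact self-similar solutions of Gauss curvature flows. I. Positive powers}, Math. Ann. 311 (1998), 251--274.

\end{thebibliography}

\end{document}
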